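\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,euscript}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}\newcommand{\bZ}{\mathbb Z}\newcommand{\bP}{\mathbb P}\newcommand{\bG}{\mathbb G}
\newcommand{\scrF}{\EuScript F}\newcommand{\scrB}{\EuScript B}\newcommand{\scrC}{\EuScript C}
\newcommand{\scrV}{\EuScript V}\newcommand{\scrY}{\EuScript Y}
\newcommand{\fg}{\mathfrak g}\newcommand{\sa}{\mathsf a}\newcommand{\sbb}{\mathsf b}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\Ext}{\operatorname{Ext}}\newcommand{\rk}{\operatorname{rk}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem*{Notation}{Notation}

\title{Floer cohomology and linear systems of quadrics}
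\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Homological projective duality relates an intersection of quadrics to a sheaf of Clifford algebras on the linear system which they span. Smith found a symplectic counterpart for pencils of even-dimensional quadrics. We prove one for any number $r\geq2$ of quadrics in $\bP^{n-1}$, whenever $n\geq\max(2r+2,3r-1)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
Let $Q_0\cap Q_1$ be the base locus of a generic pencil of quadrics in $\bP^{2g+1}$, $g\ge2$, and let $\Sigma_g$ be the double cover of the pencil branched at its singular members. Smith \cite[Theorem 1.1]{Smith} proved that
\begin{equation}\label{Eq:Smith}
D^\pi\scrF(Q_0\cap Q_1;0)\ \simeq\ D^\pi\scrF(\Sigma_g).
\end{equation}
Here $\scrF(\bullet;0)$ is the eigenvalue zero summand of the monotone Fukaya category, and $D^\pi$ is the cohomology of the split-closed triangulated envelope $Tw^\pi$. There are two reasons to look for a more general statement.

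\begin{itemize}
\item The corresponding theorem on coherent sheaves \cite{BO} was extended by Kuznetsov \cite{Kuz} to linear systems of any dimension. The curve is then replaced by a sheaf of even Clifford algebras.
\item Smith \cite[Section 1.7]{Smith} asks whether the Brauer twist which appears for nets has a symplectic analogue. He also points out that for larger systems the discriminant is unavoidably singular.
\end{itemize}

This paper extends \eqref{Eq:Smith} to any number of quadrics. We take the quadrics to be diagonal, so that the discriminant is a hyperplane arrangement and its double cover is an orbifold. The twist is supplied by a Clifford algebra.

\subsection{The theorem}
Fix distinct $\lambda_1,\dots,\lambda_n\in\bC$, and put
\[
X_l=\{[x]\in\bP^{n-1}\ :\ x_i^2=p(\lambda_i)\text{ for some polynomial $p$ of degree}\le l\}.
\]
This is a smooth $l$-dimensional complete intersection of diagonal quadrics. Let $\Gamma=\bZ_2^n$ be generated by the sign changes $\gamma_i$ of the coordinates, let $z=\gamma_1\cdots\gamma_n$, and let $G=\Gamma/\langle z\rangle$. Set
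\[
X=X_{n-r-1},\qquad X^\vee=X_{r-1},\qquad m=n-2r.
\]
Every smooth complete intersection of $r$ quadrics in $\bP^{n-1}$ is symplectomorphic to $X$. The quadrics containing $X$ are $\sum_i p(\lambda_i)x_i^2/\prod_{j\ne i}(\lambda_i-\lambda_j)$ with $\deg p\le r-1$. Thus $X^\vee$ is the $G$-cover of the linear system obtained by extracting square roots of all the diagonal entries. If $h$ is the hyperplane class, then $c_1(X)=mh$ and $c_1(X^\vee)=-mh$.

Write $\scrF(X^\vee)_\kappa$ for the Fukaya category of $X^\vee$ relative to the quadric section $D=X_{r-2}$, with a polygon $u$ weighted by $\kappa^{u\cdot D}$. In our range it is defined by classical methods and carries a $G$-action (Section \ref{Sec:Fuk}). Let $Cl_n$ be the Clifford algebra on anticommuting odd generators $\theta_i$ of square one. The crossed product $\scrF(X^\vee)_\kappa\rtimes Cl_n$ has the same objects as $\scrF(X^\vee)_\kappa$, and morphisms
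\[
hom(L,L')=\bigoplus_{S\subset\{1,\dots,n\}}CF^*(\gamma_SL,L')\otimes\theta_S,
\qquad \gamma_S=\prod_{i\in S}\gamma_i,\quad\theta_S=\prod_{i\in S}\theta_i .
\]

\begin{Theorem}\label{Thm:Main}
Let $r\ge2$ and $n\ge\max(2r+2,3r-1)$. For some $\kappa\in\bC^*$ there is a quasi-equivalence of $\bZ_2$-graded $A_\infty$-categories
\[
Tw^\pi\scrF(X;0)\ \simeq\ Tw^\pi\big(\scrF(X^\vee)_\kappa\rtimes Cl_n\big).
\]
For the underlying $\bC$-linear triangulated categories one can take $\kappa=1$.
\end{Theorem}

\subsection{Double covers}
Let $G^+\subset G$ be generated by the $\gamma_i\gamma_j$, and let $\scrY=[X^\vee/G^+]$. For $n$ even, $\scrY$ is the double cover of the linear system branched along the discriminant. For $n$ odd, it is the linear system itself with $\bZ_2$-isotropy along the discriminant. Multiplication of the even monomials $\theta_S$ defines a class $\alpha\in H^2(G^+;\bC^*)$. By the Fukaya category $\scrF(\scrY,\alpha)$ of this orbifold with discrete torsion we mean the $\alpha$-twisted orbit category of $\scrF(X^\vee)_1$ under $G^+$.

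\begin{Corollary}\label{Cor:Double}
In the range of Theorem \ref{Thm:Main}, $D^\pi\scrF(X;0)$ is equivalent to $D^\pi\scrF(\scrY,\alpha)$ if $n$ is even, and to $D^\pi(\scrF(\scrY,\alpha)\otimes Cl_1)$ if $n$ is odd.
\end{Corollary}

For $r=2$ and $n=2g+2$ the group $G^+$ acts freely and $\scrY=\Sigma_g$. The twist becomes a class in $H^2(\Sigma_g;\bC^*)$, which only changes $\kappa$, and we recover \eqref{Eq:Smith}. The other cases appear to be new. For $r=2$ and odd $n\ge7$, the dual is a sphere with $n$ orbifold points. For a net in $\bP^{2g+1}$, $g\geq3$, it is a nodal double plane with a twist, which answers Smith's question in the Fano range with the double plane understood as an orbifold.

\subsection{The remaining Fano cases}
One would like to have Theorem \ref{Thm:Main} whenever $X$ is Fano. We fall short of that, but most of the argument needs only $m\ge2$.

\begin{Theorem}\label{Thm:All}
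Let $r\geq2$ and $n\ge2r+2$. The exact Fukaya category of $X^\vee\setminus D$ is split-generated by a $G$-invariant collection of spheres. The subcategory which they form has a $G$-invariant graded deformation $\scrV$ over $\bC[q]$, non-trivial at first order, such that $Tw^\pi\scrF(X;0)\simeq Tw^\pi(\scrV|_{q=1}\rtimes Cl_n)$.
\end{Theorem}

When $2r+2\le n\le3r-2$ we do not identify $\scrV$ geometrically, and we expect that a bulk deformation of $X^\vee$ is needed (Remark \ref{Rem:Bulk}). We do not treat $m\le1$, nor compare the nodal double plane with its smoothing.

\subsection{Earlier work}
Single quadrics are treated in \cite[Section 4.1]{Smith}, and Fano hypersurfaces by Sheridan \cite{ShFano}. We use Smith's generation criterion and its consequence for Hochschild cohomology. The plan of computing in an affine part and then classifying deformations is Seidel's \cite{Quartic}, and the use of enlarged grading groups follows \cite{ShCY}. The idea that a Lefschetz pencil gives two natural transformations from the Serre functor to the identity, spanning a ``noncommutative pencil'', is also Seidel's \cite{SeII,SeVI}. Dualities exchanging subsets with their complements are familiar for hyperplane arrangements and symmetric products \cite{BLPW,DJL,LLM}, and these suggested Lemma \ref{Lem:Dual}.

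\subsection{Outline of proof}
Both $X$ and $X^\vee$ are fibres of pencils of quadric sections. There are three ingredients.
\begin{enumerate}
\item \emph{Picard--Lefschetz theory} computes the two directed algebras of vanishing cycles. They agree after tensoring with $Cl_n$.
\item \emph{Inverting the parameter.} The relative Fukaya category of $X$ extends over the value $\infty$ of its deformation parameter. Its fibre there is the exact Fukaya category of $X^\vee\setminus D$.
\item \emph{Finite determinacy.} That exact category has, up to scale, only one graded deformation which is non-trivial at first order.
\end{enumerate}

\noindent\emph{Organisation of the paper.} Section \ref{Sec:Fuk} sets up the categories, and Section \ref{Sec:Alg} is elementary algebra. Section \ref{Sec:Van} carries out (1), and Section \ref{Sec:Def} carries out (2) and (3).

\section{The Fukaya category}\label{Sec:Fuk}

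\begin{Notation}
We work over $\bC$ and assume throughout that $r,m\ge2$. Algebras and modules are graded by $\bG=\bZ\oplus\Gamma$. The integer component of a degree is its \emph{index}. Koszul signs use the parity $(i,\gamma_S)\mapsto i+|S|$. We give $\theta_i$ degree $(0,\gamma_i)$. For $I\subset\{1,\dots,n\}$, the subgroup $\Gamma_I$ and the subalgebra $Cl_I$ are generated by the elements indexed by $I$. The degree $\varpi_k=(2k-n,z)$ is even.
\end{Notation}

\subsection{A Lefschetz pencil}
Let $k\in\{r,n-r\}$, and write $p=a_0u^k-a_1u^{k-1}+\cdots$. The coefficients $a_0,a_1$ are sections of $\mathcal O(2)$ on $X_k$. The pencil $\pi=a_1/a_0$ has smooth base locus $D=X_{k-2}$ and smooth fibre $X_{k-1}$ at infinity. The complement of that fibre is double covered by
\[
Z=\{x\in\bC^n\ :\ x_i^2=p(\lambda_i),\ p\text{ monic of degree }k\},
\]
on which $\pi$ is the sum of the roots of $p$. This is a non-constant affine function on every positive-dimensional intersection of the hyperplanes $p(\lambda_i)=0$. So there is one orbit $\Gamma/\Gamma_I$ of critical points for each $k$-element set $I$, with critical value $\lambda_I=\sum_{i\in I}\lambda_i$. Near such a point the $x_i$, $i\in I$, are coordinates, and $\pi-\lambda_I$ is a non-degenerate diagonal quadratic form.

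Take $\lambda_1<\dots<\lambda_n$ real, and a base point far down the imaginary axis. Let $\bar M\cong X_{k-1}$ be the fibre there, with the Fubini--Study form. Put $M=\bar M\setminus D$, with double cover $\tilde M\subset Z$. Parallel transport in the pencil is equivariant and fixes $D$. The straight vanishing paths give spheres $V_I\subset\tilde M$, whose distinct translates are disjoint and embed in $M$. The group $\Gamma_I$ acts on $V_I\cong S^{k-1}$ by coordinate reflections.

The variety $\tilde M$ is cut out of $\bC^n$ by $n-k+1$ quadratic equations. Its residue volume form $\Omega$ satisfies $\gamma_i^*\Omega=-\Omega$. Hence $\Omega^2$ descends to $M$, and by adjunction it has a pole of order $2k-n$ along $D$.

\subsection{Relative categories}\label{Sec:Rel}
A \emph{brane} is a closed connected exact Lagrangian in $M$ with an orientation, a spin structure and a grading for $\Omega^2$. We use a countable $G$-invariant set of branes meeting every exact isotopy class. Fix one compatible almost complex structure $\mathbf J$ on $\bar M$ preserving $D$, and perturb Floer's equation only by Hamiltonian terms vanishing near $D$. This suffices for transversality: see \cite[Section 9k]{Book} for polygons, and the argument of \cite[Theorem 5.1(ii)]{FHS} for strips.

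Weighting polygons by $q^{u\cdot D}$ gives the relative Fukaya category \cite{Quartic}, over $\bC[q]$ with $q$ of index $2k-n$. At $q=0$ this is the exact Fukaya category of $M$, which is always defined. For $q\ne0$ one must exclude bubbling, and we do so in two cases.
\begin{itemize}
\item If $k=n-r$, we admit only spheres as branes. Every bubble lowers the dimension by at least $2m\ge4$. At $q=1$ we obtain a full subcategory of $\scrF(X;0)$.
\item If $k=r$, we assume $m\ge r-1$. A non-constant disc meets $D$ with some multiplicity $b>0$, and has virtual dimension $r-4-bm\le-3$. Spheres, in $\bar M$ or in $D$, have virtual dimension at most $2(r-1)-6-2m\le-6$. Any non-constant disc or sphere gives rise to a simple one \cite{Laz}. So there are none for generic $\mathbf J$, nor in generic two-parameter families.
\end{itemize}
The second count also holds if $\mathbf J$ need not preserve $D$. So in both cases the usual continuation argument shows that Floer cohomology at $q=1$ is invariant under Hamiltonian isotopies of $\bar M$. Whenever $k=r$ and $m<r-1$, statements below refer only to $q=0$.

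\subsection{Equivariance}
A generic $\mathbf J$ is not $G$-invariant, so we make the action strict algebraically, in the spirit of \cite[Remark 5.13]{Smith}. Let $H$ be the cohomological category at $q=0$, on which $G$ acts. Homological perturbation gives an $A_\infty$-structure $\mu$ on $H[q]$. It is well defined up to the pro-unipotent group $U$ of graded gauge transformations whose linear term is the identity modulo $q$. (Compare two choices using two copies of each brane \cite[Section 10a]{Book}, with almost complex structures taken from a generic path.)

Thus $G$ preserves the orbit $U\mu$, and the stabiliser of $\mu$ in $U\rtimes G$ is an extension of $G$ by a pro-unipotent group. A finite group has no $H^1$ or $H^2$ with coefficients in a complex vector space. Hence the extension splits, uniquely up to conjugacy, and any splitting is $U$-conjugate to the standard copy of $G$. So $U\mu$ contains a $G$-invariant structure, unique up to $U^G$. For $k=r$, its specialisation at $q=\kappa$ is $\scrF(X^\vee)_\kappa$.

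Grade the $V_I$, and orient them compatibly with their gradings and $\Omega$. Put
\[
B(I,J)=\bigoplus_{\gamma\in\Gamma}HF^*_{\tilde M}(\gamma V_I,V_J)=\bigoplus_{g\in G}HF^*_M(gV_I,V_J),
\qquad B_k=\bigoplus_{I,J}B(I,J).
\]
This is a $\bG$-graded algebra. Since $\gamma_i^*\Omega=-\Omega$, the parity defined by orientations is the one in our conventions. The double cover is branched along $D$, so a polygon $u$ changes $\Gamma$-degree by $z^{u\cdot D}$. The preceding argument can be run within structures having that property. The orbit category on the $V_I$ is then a $\bG$-graded $A_\infty$-structure $\scrB_k$ on $B_k[q]$, with $\deg q=\varpi_k$. We write $\scrB_k|_\kappa$ for its specialisations. Shifting an object by $\gamma\in\Gamma$ amounts to translating it.

\section{Interlacing algebras}\label{Sec:Alg}

\subsection{A normal form}
For a $k$-element set $I\subset\{1,\dots,n\}$ let $\nu_I(l)=|I\cap[1,l]|$. Write $I\le J$ if $\nu_I\ge\nu_J$, and $I\preceq J$ if $\nu_I-\nu_J$ takes values in $\{0,1\}$. The order $\le$ is Young's lattice. A \emph{box} is a covering relation, replacing some $i\in I$ by $i+1\notin I$. Two boxes on disjoint pairs $\{i,i+1\}$ span a \emph{square}. Any two maximal chains in an interval are related by flips across squares. In particular, a function on boxes which is closed on squares is a coboundary.

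\begin{Definition}\label{Def:Int}
An interlacing algebra of rank $k$ is a $\Gamma$-graded category $A$, whose objects are the $k$-element sets, such that:
\begin{enumerate}
\item $A(I,I)\cong Cl_I$;
\item $A(I,J)$ has dimension $2^{|I\cup J|}$ if $I\preceq J$, and is zero otherwise;
\item the product $A(J,K)\otimes A(I,J)\to A(I,K)$ is onto whenever $I\le J\le K$.
\end{enumerate}
\end{Definition}

The graded dimension of a $Cl_J$--$Cl_I$-bimodule is constant on cosets of $\Gamma_{I\cup J}$. So a graded bimodule of dimension $2^{|I\cup J|}$ is supported on one coset, has one-dimensional pieces, and is simple. We call the generators of $A(I,I)$ $c_i$, $i\in I$; each is unique up to sign.

\begin{Lemma}\label{Lem:Normal}
After shifting objects and changing signs of the $c_i$, there are non-zero $f_{IJ}\in A(I,J)$, for $I\preceq J$, of trivial degree and satisfying
\[
c_lf_{IJ}=f_{IJ}c_l\quad(l\in I\cap J),\qquad f_{JK}f_{IJ}=f_{IK}\quad(I\le J\le K,\ I\preceq K).
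\]
Any two interlacing algebras of rank $k$ are isomorphic up to shifts of objects.
\end{Lemma}

\begin{proof}
Fix $l$. If $I\preceq J$ and $l\notin I\cup J$, all homogeneous elements of $A(I,J)$ have the same $l$-th component of degree. By (3) this component is additive under composition. The sets avoiding $l$ form a Young lattice on the other $n-1$ elements, whose boxes and squares satisfy $\preceq$. So the component is a coboundary, and we remove it by shifting objects by $\gamma_l$. Having done this for all $l$, each non-zero $A(I,J)$ is supported on $\Gamma_{I\cup J}$. Let $f_{IJ}$ span its part of trivial degree.

For $l\in I\cap J$, define $\varepsilon_l(I,J)\in\bZ_2$ by
\[
c_lf=(-1)^{|S\setminus\{l\}|+\varepsilon_l(I,J)}fc_l\qquad\text{for $f\in A(I,J)$ of degree $\gamma_S$}.
\]
This is independent of $f$, and additive by (3). So it is a coboundary on the lattice of sets containing $l$, and we remove it by changing signs of $c_l$.

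In a product $f_{JK}c_Sf_{IJ}$, the factors $c_l$ with $l\in I\cup K$ can now be moved to the outside. If any others remain, the product vanishes because its degree is not in $\Gamma_{I\cup K}$. By (3), it follows that $f_{JK}f_{IJ}\ne0$ when $I\preceq K$.

We rescale the boxes by induction on their top $J$. If $J_1,J_2,\dots$ are the sets covered by $J$, scale $f_{J_aJ}$ so that the square through $J_1,J_a,J$ commutes. The square through $J_a,J_b,J$ is a face of a cube whose other five faces commute and whose long composite is non-zero. So it commutes too. Finally take $f_{IJ}$ to be the product along any maximal chain. These rules determine the multiplication table.
\end{proof}

\subsection{Duality}
In the graded tensor product $A\otimes Cl_n$ consider the idempotents $\epsilon_I=\prod_{i\in I}\frac12(1+\sqrt{-1}\,c_i\theta_i)$, which have trivial degree. Put $\epsilon=\sum\epsilon_I$ and $I^\dagger=\{n+1-i:i\notin I\}$.

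\begin{Lemma}\label{Lem:Dual}
If $A$ is interlacing of rank $k$, then $\epsilon(A\otimes Cl_n)\epsilon$ is graded Morita equivalent to $A\otimes Cl_n$. After reversing the numbering of $1,\dots,n$, it is interlacing of rank $n-k$, with $\epsilon_I$ corresponding to $I^\dagger$.
\end{Lemma}

\begin{proof}
The identity of $I$ is the orthogonal sum of the $2^k$ conjugates $\theta_S\epsilon_I\theta_S^{-1}$, $S\subset I$. This gives the Morita equivalence and axiom (3). It also shows that, for $I\preceq J$,
\[
\dim\epsilon_J(A\otimes Cl_n)\epsilon_I=2^{|I\cup J|+n-2k}=2^{|I^\dagger\cup J^\dagger|}.
\]
Since $\nu_{I^\dagger}(l)=l-k+\nu_I(n-l)$, the map $I\mapsto I^\dagger$ preserves $\le$ and $\preceq$, which gives (2). The $\theta_j\epsilon_I$ with $j\notin I$ generate a Clifford algebra of the right dimension, which gives (1).
\end{proof}

\subsection{Two computations}
Let $A$ be interlacing, with $2\le k\le n-2$. It is directed over the separable algebra $R=\bigoplus_I Cl_I$. So it has finite global dimension, and its linear dual $A^\vee$ is an invertible bimodule representing the Serre functor. Tensor products over $A$ will always be derived. Let $E_I=A(-,I)$ be the projective modules.

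\begin{Lemma}\label{Lem:HHA}
In trivial $\Gamma$-degree, $HH^*(A,A)$ is spanned by the unit. In $\Gamma$-degrees $1$ and $z$, $HH^*(A,A^\vee)=0$.
\end{Lemma}

\begin{proof}
Use the reduced bar complex over $R$. A cochain has one component for each chain $I_0<\dots<I_s$ with $I_0\preceq I_s$. As an $R$-bimodule, its source is generated by $f\otimes\dots\otimes f$ and by the same tensor with some distinct $c_l$, $l\notin I_0\cup I_s$, inserted. A cochain of trivial degree kills the latter, and sends the former to a multiple of $f_{I_0I_s}$. So each component is a multiple of the product map, and we obtain the simplicial cochain complex on these chains. They are the simplices of the alcove triangulation of the convex polytope
\[
\{\nu\ :\ \nu(0)=0,\ \nu(n)=k,\ 0\le\nu(l)-\nu(l-1)\le1\},
\]
the hypersimplex \cite{LP}. This proves the first claim.

For the second, $HH^*(A,A^\vee)$ is dual to $HH_*(A)=HH_*(R)$. This is spanned by the top monomials of the $Cl_I$, which have degrees $\gamma_I\ne1,z$.
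\end{proof}

\begin{Lemma}\label{Lem:Ext}
Let $J=\{1,\dots,k-1,n\}$, and let $S_J$ be the simple quotient of $E_J$. Then $\Ext^1(S_J,E_J)$ and $\Ext^{n-k}(S_J,E_J)$ have dimensions $2^k$ and $2^{k+1}$.
\end{Lemma}

\begin{proof}
The sets below $J$ are $I_j=\{1,\dots,k-1,j\}$, $k\le j\le n$. Write $E_j$ for their projectives, and $f_j:E_{j-1}\to E_j$ for the boxes. By Lemma \ref{Lem:Normal}, $f_{k+1}$ is injective and $\ker f_{j+1}=\operatorname{im}(c_jf_j)$ for $j>k$. So $S_J$ is resolved by
\[
E_k^{\oplus2}\to\dots\to E_{n-1}^{\oplus2}\to E_n,
\]
where the last map is $(f_n,c_nf_n)$ and the others are $c_jf_j\oplus c_jf_j$. Apply $\Hom(-,E_n)$. In units of $2^{k-1}$, the terms have dimensions $2,8,\dots,8$ and the differentials have ranks $2,4,\dots,4$.
\end{proof}

\section{From the vanishing cycles to the interlacing algebra}\label{Sec:Van}

\subsection{Half twists}
Let the $\lambda_i$ vary, and choose a $G$-invariant Hamiltonian connection on the family of fibres $\bar M$ which preserves $D$. A continuous family of vanishing cycles then gives an exact isotopy. In particular, the $V_I$ do not depend on the increasing real sequence $\lambda$.

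\begin{Lemma}\label{Lem:Basic}
\begin{enumerate}
\item $B(I,J)=0$ if $I$ and $J$ are incomparable.
\item $B(I,I)$ has dimension $2^k$ in each of the indices $0$ and $k-1$, and vanishes otherwise. Its index zero part is $Cl_I$.
\item $\dim B(I,J)=2^{k+1}$ for $I=\{1,\dots,k\}$ and $J=\{1,\dots,k-1,k+1\}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) We have $\lambda_J-\lambda_I=\sum_l(\nu_I(l)-\nu_J(l))(\lambda_{l+1}-\lambda_l)$, so we can arrange that $\lambda_I=\lambda_J$. The spheres then come from different critical points along one path, and are disjoint.

(2) Only $\gamma\in\Gamma_I$ contributes, and each gives a copy of $H^*(S^{k-1})$. The reflection $\gamma_i$ preserves the grading of $V_I$ and reverses its orientation. A lift of $\gamma_i$ to the Pin structure therefore defines an invertible odd element $c_i$ of index zero. That structure is induced from the thimble, at whose centre the $\gamma_i$ are orthogonal reflections, so their lifts anticommute. The non-trivial automorphism of a Pin structure acts by $-1$ on Floer cochains \cite[Section 11]{Book}. Hence $c_ic_j=-c_jc_i$.

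(3) The two smallest critical values are $\lambda_I<\lambda_J$. Compare the vanishing cycles in a real fibre between them. Each thimble lies in the fixed locus of an involution $x_j\mapsto\pm\bar x_j$: the one on which $\pi$ has a local minimum, for $I$, and a local maximum, for $J$. The roots of $p$ move to the right in the first case and to the left in the second. So for each $j<k$, the coordinate $x_j$ is real on one sphere and imaginary on the other.

Translates can therefore meet only at the $2^{n-k+1}$ points where $x_1=\dots=x_{k-1}=0$. They do so transversely, since these functions are local coordinates. Each of the $2^{n-k}$ disjoint translates of $V_I$ contains two such points. So does $V_J$, and its two points differ by $\gamma_{k+1}\notin\Gamma_I$. Hence exactly two translates of $V_I$ meet $V_J$, once each.
\end{proof}

Let $\beta_i$ be the monodromy of the half twist in which $\lambda_i$ passes below $\lambda_{i+1}$, followed by the transposition $s_i$ of the coordinates $x_i,x_{i+1}$. It normalises $\Gamma$. Take $\lambda_i,\lambda_{i+1}$ very close together, and the other $\lambda_j$ generic. Then the pairs $\lambda_I,\lambda_{s_iI}$ undergo disjoint half twists, and the remaining critical values stay fixed. Up to shifts, which we suppress, we read off
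\begin{equation}\label{Eq:Slide}
\beta_iV_I\cong V_{s_iI}\ \text{ if }s_iI\ge I,\qquad \beta_i^{-1}V_I\cong V_{s_iI}\ \text{ if }s_iI\le I.
\end{equation}
In the remaining cases the vanishing path undergoes a Hurwitz move. Dehn twists act as algebraic twists \cite[Corollary 17.17]{Book}, so a box $I<I'=s_iI$ gives exact triangles
\begin{gather}
\beta_iV_{I'}\to V_I\to\textstyle\bigoplus_{W'}HF^*(V_I,W')^\vee\otimes W',\label{Eq:T1}\\
\textstyle\bigoplus_WHF^*(W,V_{I'})\otimes W\to V_{I'}\to\beta_i^{-1}V_I.\label{Eq:T2}
\end{gather}
Here $W$ and $W'$ run over the distinct translates of $V_I$ and $V_{I'}$.

\subsection{The Floer algebra}
Let $A_k=\bigoplus_ICl_I\oplus\bigoplus_{I<J}B(I,J)$ be the directed subalgebra of $B_k$.

\begin{Proposition}\label{Prop:Floer}
$A_k$ is an interlacing algebra. For suitable gradings of the $V_I$ it lies in index zero, and $B_k$ is the trivial extension $A_k\oplus A_k^\vee[1-k]$.
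\end{Proposition}

\begin{proof}
Encode a pair $(I,J)$ by a word of length $n$. Its $l$-th letter is $\sa$, $\sbb$, $\mathsf2$ or $\mathsf0$, according as $l$ lies in $I$ only, in $J$ only, in both, or in neither. By \eqref{Eq:Slide}, exchanging two adjacent letters other than $\{\sa,\sbb\}$ preserves $\dim B(I,J)$. So this dimension is a function $\rk(w)$ of the subword $w$ in $\sa,\sbb$. Regard $\sa$ as a step up and $\sbb$ as a step down. Then $I\le J$ means that $w$ is a Dyck word, and $I\preceq J$ means that $w=(\sa\sbb)^l$. By Lemma \ref{Lem:Basic}, $\rk(\sa\sbb)=2^{k+1}$, and $\rk(w)=0$ if $w$ reaches both positive and negative heights.

\emph{Step 1: alternating words.} Suppose $I<I'=s_iI$ and $s_iJ\le J$. Then \eqref{Eq:T1} and \eqref{Eq:Slide} give an exact triangle
\begin{equation}\label{Eq:Skein}
B(I',J)\otimes_{Cl_{I'}}B(I,I')\longrightarrow B(I,J)\longrightarrow B(s_iI,s_iJ).
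\end{equation}
The first map is the product, and its source has dimension $2\dim B(I',J)$. Let $w=w'\sa\sbb w''$, with the displayed letters at $i,i+1$. The outer terms then have words $w'w''$ and $w'\sbb\sa w''$. If $w',w''$ are Dyck words, not both empty, the third term vanishes. In that case the product is an isomorphism, and
\begin{equation}\label{Eq:Delete}
\rk(w'\sa\sbb w'')=2\rk(w'w'').
\end{equation}
Thus $\rk((\sa\sbb)^l)=2^{k+l}=2^{|I\cup J|}$ for $l\geq1$. Moreover, in a square both products are onto.

\emph{Step 2: products.} Let $I\preceq J$ be neither equal nor a box. Let $i$ be the position of the first $\sa$, and consider the next letter.
\begin{itemize}
\item If it is $\sbb$, the product in \eqref{Eq:Skein} is onto by Step 1.
\item If it is $\mathsf0$, the terms of \eqref{Eq:Skein} have dimensions $2\rk(w),\rk(w),\rk(w)$. Exactness forces the product to be onto.
\item If it is $\mathsf2$, apply \eqref{Eq:T2} to the box $s_iJ<J$. The same count shows that $B(s_iJ,J)\otimes B(I,s_iJ)\to B(I,J)$ is onto.
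\end{itemize}
By induction, $B(I,J)$ is spanned by products along some maximal chain. Flips across squares do not change this span, so every maximal chain will do. This proves axiom (3) when $I\preceq K$.

\emph{Step 3: vanishing.} First take $w=\sa\sa\sbb\sbb$, placed at positions $1,\dots,4$, and omit common elements from the notation. Applying $\beta_2$ and then \eqref{Eq:T1}, we find that $B(12,34)$ has the dimension of the cone of
\[
B(13,24)\longrightarrow\Hom_{Cl_{34}}\big(B(24,34),B(13,34)\big).
\]
Both sides have dimension $2^{k+2}$. The source is a simple graded bimodule, and the map is non-zero by Step 2, since $13\preceq34$. So it is an isomorphism, and $\rk(\sa\sa\sbb\sbb)=0$.

For any Dyck word $w$ of height at least two, we show that $\rk(w)=0$ by induction on the area under it. Apply \eqref{Eq:Skein} at a highest peak. Either both outer words still have height at least two, and we are done, or $w=(\sa\sbb)^l\sa\sa\sbb\sbb(\sa\sbb)^{l'}$. In the latter case \eqref{Eq:Delete} reduces us to $\sa\sa\sbb\sbb$. Hence $A_k$ is interlacing.

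\emph{Step 4: gradings.} Each non-zero $A_k(I,J)$ is simple, so lies in a single index. This index is additive by axiom (3), hence is a coboundary, and can be removed by regrading the $V_I$. Poincar\'e duality in Floer cohomology is $G$-invariant, and gives a non-degenerate supersymmetric trace on $B_k$ supported in degree $(k-1,1)$. It identifies the rest of $B_k$ with $A_k^\vee[1-k]$, which squares to zero for index reasons.
\end{proof}

Since $R$ is separable, the normalised $R$-multilinear Hochschild cochains form a quasi-isomorphic dg Lie subalgebra. We use these from now on, and take $\scrB_k$ to be of that form. In the cases of Section \ref{Sec:Rel} neither curvature nor bounding cochains can arise, because $B(I,I)$ vanishes in degrees $2-b\varpi_k$ and $1-b\varpi_k$ for $b\ge1$.

\subsection{Twisting and generation}
For index reasons $A_k$ is an $A_\infty$-subalgebra of $\scrB_k|_0$. Putting $P_k=A_k^\vee[-k]$, we get an exact triangle of $A_k$-bimodules, as in \cite{SeI}:
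\begin{equation}\label{Eq:Bimod}
P_k\longrightarrow A_k\longrightarrow\scrB_k|_0 .
\end{equation}

Let $\tau$ be the monodromy around all the critical values. The rescaling $x\mapsto y^{-1/2}x$ identifies $\pi^{-1}(y)\subset Z$ with $\{a_0=1/y,\ a_1=1\}$, and these varieties form a smooth family across $y=\infty$. One circuit changes the sign of $y^{1/2}$, and $\Omega$ has weight $2k-n-2$ under rescaling. Exactly as for weighted homogeneous singularities \cite[Section 4c]{Graded}, it follows that for any brane
\begin{equation}\label{Eq:Shift}
\tau L\cong L[2-\varpi_k].
\end{equation}

\begin{Lemma}\label{Lem:Serre}
$E_I\otimes P_k^{-1}\otimes\scrB_k|_0\cong(E_I\otimes\scrB_k|_0)[\varpi_k]$ as $\scrB_k|_0$-modules.
\end{Lemma}

\begin{proof}
Write $\iota=-\otimes\scrB_k|_0$. By \eqref{Eq:Bimod}, $\iota$ is an isomorphism on $\Hom^*(E,E')$ whenever $\Hom^*(E',E)=0$. So it takes mutations of exceptional collections to algebraic twists, hence to Hurwitz moves. The translates of the projectives form a full exceptional collection of graded modules. The Serre functor sends the last member of such a collection to its left mutation through all the others \cite{BK}. Hence some mutation of our collection has last member $E=E_I\otimes(A_k^\vee)^{-1}$. The twist in the $(k-1)$-sphere $\iota E$ shifts it by $[2-k]$, and the remaining twists then carry it to $\iota E_I[2-k]$. Thus $\tau\iota E\cong\iota E_I[2-k]$. Now compare with \eqref{Eq:Shift}.
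\end{proof}

\begin{Lemma}\label{Lem:Gen}
The translates of the $V_I$ split-generate $\scrF(X^\vee)_\kappa$ for $k=r$, and $\scrF(X;0)$ for $k=n-r$. Moreover, every non-invertible $t\in HH^*(\scrF(X;0))$ satisfies $t^{\max(r,3)}=0$.
\end{Lemma}

\begin{proof}
Let $k=r$ and let $L$ be a brane. Apply to $L$, over $\bC[q]$, the sequence of algebraic twists corresponding to $\tau^l$. We get a morphism $L\to L'$ whose cone is built from vanishing cycles, and $L'|_0\cong L[l(m+2)]$ by \eqref{Eq:Shift}. For large $l$, the cohomology of $hom(L,L')|_0$ lies in negative index. Since $q$ has negative index, so does that of $hom(L,L')$. The morphism therefore vanishes, and $L[1]$ is a summand of its cone.

For $k=n-r$ we use \cite[Proposition 3.9 and Corollary 3.11]{Smith}. These concern a Lefschetz fibration over $\bP^1$ whose vanishing cycles lie in $\scrF(X;0)$, and whose holomorphic sections sweep out a multiple of $c_1(X)$ in the fibre $X$. They say that the vanishing cycles then split-generate, and that $HH^*(\scrF(X;0))$ is the ring $QH^*(X;0)$.

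Take the graph of our pencil. A section which has degree $\delta\ge0$ in $X_k$ has vertical Chern number $m\delta-1$, so contributes only if $\delta=0$. These constant sections are regular, their normal bundles being sums of copies of $\mathcal O$ and one $\mathcal O(-1)$. They sweep out $D$, so the criterion applies.

Finally, $QH^*(X)$ is generated by $h$ and the primitive classes, and satisfies $h^{m+r}=4^rh^r$. Primitive classes are killed by $h$, and the product of two of them is a polynomial in $h$; see \cite{Beauville,Givental,Hu}. In the zero summand, $h^r=0$ and such a product is a multiple of $h^{r-1}$. So $QH^*(X;0)$ is local, and the $\max(r,3)$-th power of its maximal ideal vanishes.
\end{proof}

\subsection{Crossing the divisor}

\begin{Lemma}\label{Lem:Nontrivial}
Suppose $\scrB_k$ is put in a gauge in which $A_k$ is an undeformed subalgebra. Then $\scrB_k|_1$ and $\scrB_k|_0$ are not quasi-isomorphic as $\bZ_2$-graded $A_k$-bimodules.
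\end{Lemma}

\begin{proof}
Let $I=\{1,\dots,k\}$ and $J=\{1,\dots,k-1,n\}$. By \eqref{Eq:Slide}, $\beta_{n-1}\cdots\beta_1V_I\cong V_J$. Put $V'=\beta_{n-1}^{-1}\cdots\beta_1^{-1}V_I$. The two braids differ by the loop in which $\lambda_1$ runs round a large circle. After dividing $x_1$ by $\lambda_1^{(k-1)/2}$, the varieties $X_{k-1}$ form a smooth family across $\lambda_1=\infty$. So the monodromy of this loop on $\bar M$ is Hamiltonian isotopic to $\gamma_1^{k-1}$. Hence, in the orbit category at $q=1$,
\begin{equation}\label{Eq:Drop}
\dim\Hom^*(V',V_J)\le\dim B(J,J)=2^{k+1}.
\end{equation}

On the other hand $V'\cong\beta_{n-1}^{-1}\cdots\beta_k^{-1}V_I$. Cluster $\lambda_k,\dots,\lambda_n$, so that the sets $I_j$ of Lemma \ref{Lem:Ext} give the smallest critical values. The vanishing path of $V'$ passes above $\lambda_{I_k},\dots,\lambda_{I_{n-1}}$ and ends at $\lambda_J$. So at $q=0$, $V'$ is the image of the left mutation of $E_J$ through all lower projectives, which is $S_J$. The obstructions to lifting this to an isomorphism $V'\cong S_J\otimes\scrB_k$ lie in $H^{1-b(2k-n)}(S^{k-1})$, $b\ge1$. These groups vanish in both cases of Section \ref{Sec:Rel}.

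The left side of \eqref{Eq:Drop} is therefore the dimension of $\Ext^*_{A_k}(S_J,E_J\otimes\scrB_k|_1)$. Replace $\scrB_k|_1$ here by $\scrB_k|_0$, and use \eqref{Eq:Bimod}. By Serre duality $\Ext^*(S_J,E_J\otimes P_k)$ lies in index $k$, which is neither $1$ nor $n-k$. So both groups of Lemma \ref{Lem:Ext} survive, and the dimension is at least $3\cdot2^k$.
\end{proof}

\section{From the base locus to the dual variety}\label{Sec:Def}

\begin{Notation}
Put $\varpi=(m,z)=\varpi_{n-r}=-\varpi_r$, and
\[
A=A_r,\qquad N=A^\vee[1-r],\qquad P=N[-1],\qquad\scrB=\scrB_r,\qquad\scrC=\epsilon(\scrB_{n-r}\otimes Cl_n)\epsilon.
\]
Write $\scrB_0,\scrC_0$ for the specialisations at zero. Only degrees in the subgroup $\bZ\oplus\langle z\rangle$ are considered in Hochschild groups.
\end{Notation}

\subsection{Two natural transformations}
The algebra underlying $\scrB_0$ is $A\oplus N$. By Lemmas \ref{Lem:Normal} and \ref{Lem:Dual}, the index zero part of $\scrC_0$ can also be identified with $A$. The supersymmetric trace of $Cl_n$ is supported in degree $z$, so the algebra underlying $\scrC_0$ is $A\oplus N[-\varpi]$. Thus \eqref{Eq:Bimod} gives two triangles of $A$-bimodules
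\begin{equation}\label{Eq:Two}
P\xrightarrow{\ \sigma\ }A\longrightarrow\scrB_0,\qquad\qquad P[-\varpi]\xrightarrow{\ \rho\ }A\longrightarrow\scrC_0.
\end{equation}

\begin{Lemma}\label{Lem:Period}
$\rho\otimes\mathrm{id}:P[-\varpi]\otimes\scrB_0\to\scrB_0$ is a quasi-isomorphism.
\end{Lemma}

\begin{proof}
By Lemma \ref{Lem:Serre} for $k=n-r$, the cohomology of $P^{-1}\otimes\scrC_0$ lies in indices $0$ and $m+r-1$. Tensor both triangles with $P^{-1}$. Since $0<m-1<m<m+r-1$, both maps in
\[
A[-\varpi]\xrightarrow{\ \rho\ }P^{-1}\longrightarrow P^{-1}\otimes\scrB_0
\]
are isomorphisms on cohomology in index $m$. Their composite extends to the map of right $\scrB_0$-modules $\scrB_0[-\varpi]\to P^{-1}\otimes\scrB_0$ adjoint to $\rho\otimes\mathrm{id}$. By Lemma \ref{Lem:Serre} for $k=r$, its $I$-th summand is an endomorphism of $(E_I\otimes\scrB_0)[-\varpi]$. It is given by a non-zero homogeneous element of $Cl_I$, so is invertible.
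\end{proof}

\subsection{Hochschild cohomology}

\begin{Lemma}\label{Lem:HHAB}
$HH^*(A,\scrB_0)$ has a basis consisting of the unit and one class of the odd degree $(n-1,z)$.
\end{Lemma}

\begin{proof}
By Lemma \ref{Lem:HHA}, $HH^*(A,P)=0$, so $HH^*(A,\scrB_0)=HH^*(A,A)$. Next use Lemma \ref{Lem:Period}, the triangle $P^{\otimes2}\to P\to P\otimes\scrB_0$, and Serre duality for $A$-bimodules. For any degree $g$ these give
\[
HH^g(A,\scrB_0)\cong HH^{g-\varpi}(A,P\otimes\scrB_0)\cong HH^{g-\varpi+1}(A,P^{\otimes2})\cong HH^{(n-1,z)-g}(A,A)^\vee .
\]
So the part in $\Gamma$-degree $z$ is dual to the part in trivial $\Gamma$-degree, which is known by Lemma \ref{Lem:HHA}.
\end{proof}

Let $F^p\subset CC^*(\scrB_0)$ consist of the cochains which vanish unless at least $p$ inputs lie in $N$. Since $A$ is a subalgebra, this is a complete multiplicative filtration by subcomplexes. The quotient $F^p/F^{p+1}$ is the bar complex computing bimodule maps $N[1]^{\otimes p}=P^{\otimes p}[2p]\to\scrB_0$. By Lemma \ref{Lem:Period},
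\[
H^g(F^p/F^{p+1})\cong HH^{g-p(2+\varpi)}(A,\scrB_0),
\]
and the unit corresponds to the $p$-th power of $\rho\in H^{2+\varpi}(F^1/F^2)$. The equation $p(2+\varpi)=2+b\varpi$ says that $b-p$ is an even number $2l$ and that $p=1+lm$. Lemma \ref{Lem:HHAB} now gives:

\begin{Corollary}\label{Cor:E1}
\begin{enumerate}
\item $H^{2+b\varpi}(F^p/F^{p+1})=0$ unless $(p,b)=(1+lm,\,1+l(m+2))$ for some $l\ge0$, in which case it is spanned by $\rho^p\neq0$.
\item $H^{1+b\varpi}(F^p/F^{p+1})=0$ for $b\le0$.
\end{enumerate}
\end{Corollary}

A \emph{graded deformation} of $\scrB_0$ is a $\bG$-graded $A_\infty$-structure $\mu=\sum_{b\geq0}q^b\mu_b$, with $\deg q=-\varpi$, which reduces to $\scrB_0$. Its first order class lies in $HH^{2+\varpi}(\scrB_0)$. By Corollary \ref{Cor:E1}, this group injects into the line $H^{2+\varpi}(F^1/F^2)$.

\begin{Lemma}\label{Lem:First}
If $m\ge r-1$, the first order class of $\scrB$ is non-zero.
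\end{Lemma}

\begin{proof}
Otherwise we can gauge $\mu_1$ to zero. Suppose $\mu_1,\dots,\mu_{b-1}\in F^2$, with $b\ge2$. The Maurer--Cartan equation shows that $\mu_b$ is a cocycle modulo $F^2$. By Corollary \ref{Cor:E1}(1), a gauge transformation of order $q^b$ moves it into $F^2$. In the limit all $\mu_b$, $b\geq1$, lie in $F^2$. Then neither the subalgebra $A$ nor the $A$-bimodule $\scrB$ is deformed, contradicting Lemma \ref{Lem:Nontrivial}.
\end{proof}

\subsection{Inverting the parameter}

\begin{Proposition}\label{Prop:Invert}
There is a graded deformation $\scrB'$ of $\scrB_0$, containing $A$ as an undeformed subalgebra, with $\scrB'|_1\cong\scrC|_1$. Its first order term represents a non-zero multiple of $\rho$ in $H^*(F^1/F^2)$.
\end{Proposition}

\begin{proof}
Identify $N[-\varpi]$ with $N$; this involves no signs, as $\varpi$ is even. Say that a cochain on $A\oplus N$ has \emph{weight} $j$ if its number of inputs in $N$ exceeds its number of outputs in $N$ by $j$. Let $\fg^i_{a,b}$ be the Hochschild cochains of the associative algebra $A\oplus N$ of weight $j=a+b$ and degree $i+b\varpi$. They have $i+j(r-1)+bm$ inputs, and the bracket is additive in $(a,b)$.

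The operations of $\scrB_0$ lie in the spaces $\fg^2_{a,0}$, $a\ge0$. The weight $j$ part of the order $a$ term of $\scrC$ lies in $\fg^2_{a,j-a}$. So we can write
\[
\scrC|_1=\sum_{a\ge0,\ b}\mu_{a,b},\qquad\scrC_0=\sum_b\mu_{0,b},\qquad\mu_{a,b}\in\fg^2_{a,b}.
\]
Here $\mu_{0,0}$ is the product. Every other term has weight at least one, since it must have an input. The $A$-valued part of $\mu_{0,1}$ represents $\rho$.

For $j\ge1$, the $N$-valued cochains of weight $j$ form a subcomplex with cohomology $HH^{*-2j-1}(A,P^{-j})$, and the quotient has cohomology $HH^{*-2j}(A,P^{-j})$. By Lemma \ref{Lem:Period}, the cone of $\sigma:P^{1-j}\to P^{-j}$ is $\scrB_0[-j\varpi]$. So $P^{-j}$ has no cohomology in negative index, and has $A$ in index zero. Consequently, in weights $j\ge1$,
\begin{equation}\label{Eq:Vanish}
H^2(\fg_{a,b})=0\ \ (b<0),\qquad H^2(\fg_{a,0})=0\ \ (a\ge2),\qquad H^2(\fg_{1,0})=\bC\sigma .
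\end{equation}

We first remove the terms with $b<0$. Take such a non-zero term with $a$ minimal, and then with $b$ minimal. It is a cocycle by the Maurer--Cartan equation. By \eqref{Eq:Vanish} it is killed by exponentiating an element of $\fg^1_{a,b}$, and this otherwise affects only later terms. For a given number of inputs only finitely many $(a,b)$ occur, so the process converges. It changes neither $A$ nor $\scrC_0$.

Now $\mu_{1,0}$ is a cocycle. If it were exact, we could remove it in the same way. All terms with $a\ge1$ would then have weight at least two, so $\scrC|_1$ and $\scrC_0$ would be the same $A$-bimodule. By Morita equivalence this contradicts Lemma \ref{Lem:Nontrivial}.

So after rescaling $N$ we have $[\mu_{1,0}]=\sigma$, which is also the class of the weight one term of $\scrB_0$. By \eqref{Eq:Vanish} and induction on $a\geq1$, gauge transformations from the $\fg^1_{a,0}$ make $\sum_a\mu_{a,0}$ equal to $\scrB_0$. These leave $\mu_{0,1}$ unchanged. Take $\scrB'=\sum_{a,b\ge0}q^b\mu_{a,b}$.
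\end{proof}

\subsection{Finite determinacy}

\begin{Proposition}\label{Prop:Det}
Suppose $m\ge r-1$. Any graded deformation $\mu$ of $\scrB_0$ with non-zero first order class is gauge equivalent to $\scrB'$ after a substitution $q\mapsto\kappa q$, $\kappa\in\bC^*$.
\end{Proposition}

\begin{proof}
Let $\mu'$ be the structure on $\scrB'$, and $\partial$ its Hochschild differential. Then $t=d\mu'/dq$ is a $\partial$-cocycle of degree $2+\varpi$. We claim that
\begin{equation}\label{Eq:Eta}
q^{m+3}t^{m+1}=\partial\eta\qquad\text{for some $\eta$ of degree one divisible by $q$.}
\end{equation}

In trivial $G$-degree, the Hochschild cohomology of $\scrB'|_1\cong\scrC|_1$ is the $G$-invariant subring of $HH^*(\scrF(X;0))$. This follows from Morita invariance, split-generation, and $HH^*(Cl_n)=\bC$. The class of $t$ has no length zero term, so is not invertible. Since $m+1\ge\max(r,3)$, Lemma \ref{Lem:Gen} shows that $t^{m+1}$ is exact at $q=1$. Taking a homogeneous primitive, we solve \eqref{Eq:Eta} with $\eta\in\prod_{b\in\bZ}q^bCC^{1+b\varpi}(\scrB_0)$.

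The image of $\eta$ in the quotient complex $\prod_{b\le0}q^bCC^{*+b\varpi}(\scrB_0)$ is a cocycle. That complex is completely filtered by the $F^p$, because $A$ is a subalgebra of $\scrB'$. In each degree of $F^p/F^{p+1}$ only finitely many $b\le0$ occur. So by Corollary \ref{Cor:E1}(2) the complex has no cohomology in degree one. Subtracting a coboundary from $\eta$ proves \eqref{Eq:Eta}.

The first order classes of $\mu$ and $\mu'$ span the same line. So after rescaling $q$ and a gauge transformation, $\mu\equiv\mu'$ modulo $q^2$. Suppose they agree modulo $q^b$, with $b\ge2$. Then $\mu_b-\mu'_b$ is a cocycle for $\scrB_0$. If it is exact, a gauge transformation of order $q^b$ removes it.

By Corollary \ref{Cor:E1}(1), it is exact unless $b=1+l(m+2)$ with $l\ge1$. In that case it is cohomologous to a multiple of $t^{1+lm}|_{q=0}$, since $t|_{q=0}$ has leading term a non-zero multiple of $\rho$. The cup product $\eta_l=\eta\cdot(q^{m+2}t^m)^{l-1}$ satisfies $\partial\eta_l=q^bt^{1+lm}$. As $\eta_l$ is divisible by $q$, exponentiating $c\,\eta_l$ changes $\mu'$ by $\pm c\,q^bt^{1+lm}$ modulo $q^{b+1}$. So in all cases we can gauge $\mu$ to agree with $\mu'$ to one more order. The orders of these gauge transformations tend to infinity, so their composite converges. By homogeneity, each of its components is polynomial in $q$.
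\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorems \ref{Thm:Main} and \ref{Thm:All}]
Specialising $q$ retains the parity and the $G$-degree. By Proposition \ref{Prop:Invert}, $\scrB_{n-r}|_1\otimes Cl_n$ is graded Morita equivalent to $\scrB'|_1$. The algebra $Cl_n\otimes Cl_n$ is graded Morita equivalent to $\bC$, by the idempotent of Lemma \ref{Lem:Dual}. Hence $\scrB_{n-r}|_1$ is graded Morita equivalent to $\scrB'|_1\otimes Cl_n$.

Now pass to $G$-covers, that is, adjoin all $G$-shifts of objects and keep morphisms of trivial $G$-degree. The cover of $\scrB_{n-r}|_1$ is the subcategory of $\scrF(X;0)$ formed by the vanishing cycles. If $\scrV$ is the cover of $\scrB'$, then the cover of $\scrB'|_1\otimes Cl_n$ is $\scrV|_{q=1}\rtimes Cl_n$. With Lemma \ref{Lem:Gen}, this proves Theorem \ref{Thm:All}.

If $m\ge r-1$, Lemma \ref{Lem:First} and Proposition \ref{Prop:Det} give $\scrB'|_1\cong\scrB|_\kappa$. Lemma \ref{Lem:Gen} then gives the quasi-equivalence of Theorem \ref{Thm:Main}.

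The underlying triangulated category depends only on the associated two-periodic $\bZ$-graded $A_\infty$-category. In that category, multiply a generator of index $i$ placed in degree $j$ by $\zeta^{i-j}$. An operation of order $q^b$ changes $i-j$ by $bm$. So this rescaling replaces $\kappa$ by $\zeta^m\kappa$, which can be made equal to $1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Double}]
Scale $\omega=\theta_1\cdots\theta_n$ to have square one. Since $z$ acts trivially on $X^\vee$, $\omega$ is an endomorphism of every object $L$ of the crossed product. If $n$ is odd, $Cl_n$ is the tensor product of its even part with $\bC[\omega]=Cl_1$, which gives the claim. If $n$ is even, $\omega$ splits $L$ into summands $L_\pm$, and $\theta_1$ identifies $L_-$ with $(\gamma_1L)_+[1]$. The full subcategory on the $L_+$ is the $\alpha$-twisted orbit category of $G^+$.
\end{proof}

\begin{Remark}\label{Rem:Bulk}
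When $m<r-1$, the argument for Proposition \ref{Prop:Det} leaves the classes $t^{1+lm}$ with $1\le l\le(r-2)/m$. These are exactly the exponents for which $h^{1+lm}\in H^*(X^\vee)$ is non-zero. We expect $\scrV$ to be the Fukaya category of $X^\vee$ with a bulk deformation by those classes, but have not proved this.
\end{Remark}

\end{document}
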